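\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Thm]{Example}
\newcommand{\E}{\mathrm{E}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Universality in the random assignment problem]{Universality in the
random assignment problem\\ and the cheapest Latin square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal cost in the planar three-dimensional random
assignment problem, that is, the cost of the cheapest Latin square of order
$n$, is asymptotic to $\ga_3 n$, where $\ga_3$ is also the limit constant of
the axial problem. Only the order of magnitude was known. The main step is a
universality theorem: in every regular $k$-partite $k$-uniform hypergraph with
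small codegrees, the scaled cost of the cheapest matching covering a given
proportion $\al<1$ of the vertices has a limit which depends only on $k$ and
$\al$. The proof needs neither replica symmetry nor decay of correlations.
\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}
Let the positions of $[n]^k$ have independent exp(1)-distributed costs. An
\emph{axial assignment} is a set of $n$ positions, no two of which agree in any
coordinate. For $k=3$, a \emph{planar assignment} is a set of $n^2$ positions,
exactly one on each axis-parallel line. This is the same thing as a Latin
square of order $n$. We write $A_k(n)$ and $L(n)$ for the smallest total cost
of an axial and of a planar assignment, respectively.

For $k=2$ much is known. Aldous \cite{A} proved that $\E A_2(n)\to\pi^2/6$. The
approach begun by Linusson and W\"astlund in \cite{LW00} led to a proof
\cite{LW04} of the exact formulas of Parisi and of Coppersmith and Sorkin,
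which were proved independently in \cite{NPS}. The distribution of $A_2(n)$ can
now be computed \cite{W}, and is asymptotically normal \cite{M}.

In three dimensions, Frieze and Sorkin \cite{FS} showed that $L(n)$ is of order
at least $n$ and at most $n\log n$. Frankston, Kahn, Narayanan and Park
\cite{FKNP} proved that $\E A_k(n)=\Theta(n^{2-k})$. Their theorem, together
with the work of Jain and Pham \cite{JP} and of Keevash \cite{K}, gives
$\E L(n)=\Theta(n)$. For the axial problem, Martin, M\'ezard and Rivoire
\cite{MMR} predict by the cavity method that $nA_3(n)$ tends to a constant close
to $3.13$, and that replica symmetry is broken. One therefore does not expect
the local methods used for $k=2$ to apply.

We show that the planar problem has a limit constant, and that it is the
constant of the axial problem.

\begin{Thm}\label{T:latin}
There are constants $\ga_k\in(0,\infty)$ such that, as $n\to\infty$,
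\[
\frac{L(n)}{n}\to\ga_3\qquad\text{and}\qquad n^{k-2}A_k(n)\to\ga_k\quad(k\ge2)
\]
in $L^1$, and hence in probability.
\end{Thm}

The axial statement serves to identify the constant. That the two constants
agree is an instance of a much more general fact.

\subsection{The Main Theorem}
Fix $k\ge2$. A \emph{host} $H$ consists of disjoint finite \emph{classes}
$V_1,\dots,V_k$ of vertices, and a \emph{rate} $r(e)\ge0$ for every
\emph{position} $e\in V_1\times\dots\times V_k$. The costs are independent, and
the cost of $e$ is exponential with rate $r(e)$ (infinite if $r(e)=0$). An
\emph{$s$-assignment} is a set of $s$ pairwise disjoint positions, and $C_s(H)$
is the smallest cost of an $s$-assignment.

The \emph{degree} $d(v)$ of a vertex is the total rate of the positions
containing it. The \emph{codegree} of two vertices is the total rate of the
positions containing both. A sequence of hosts $H_N$, where $N\to\infty$
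through some set of integers, is \emph{regular} if the classes have size
$(1+o(1))N$ and, uniformly, the degrees are $1+o(1)$ and the codegrees are
$o(1)$. An example is the \emph{complete host} $K_N$, with classes of size $N$
and all rates equal to $N^{1-k}$.

\begin{Thm}[Main Theorem]\label{T:main}
For every $k\ge2$ there is a continuous convex function $\ga_k(\al)$ on $[0,1]$
such that for every regular sequence of hosts and every $\al\in(0,1)$,
\[
\frac{C_{\lfloor\al N\rfloor}(H_N)}{N}\to\ga_k(\al)\quad\text{in probability.}
\]
\end{Thm}

The constant of Theorem \ref{T:latin} is $\ga_k=\ga_k(1)$. Every $D$-regular
$k$-partite $k$-uniform hypergraph with codegrees $o(D)$ is covered, by giving
its edges rate $1/D$. These are the conditions under which Pippenger's theorem
(see \cite{PS}) gives an almost perfect matching. No symmetry or expansion is
assumed, and $D$ may grow arbitrarily slowly. The closest earlier results that
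we know of concern graphs: spanning trees in regular graphs \cite{BFM}, and
matchings in random graphs \cite{FJ}.

\begin{Example}
For $k=2$, the Coppersmith--Sorkin formula for $K_N$ gives
\[
\ga_2(\al)=\iint_{x,y\ge0,\ x+y<\al}\frac{dx\,dy}{(1-x)(1-y)}.
\]
\end{Example}

\begin{Example}\label{E:planar}
Let $1\le s<d$, and ask for positions in $[n]^d$, no two of which agree in $s$
coordinates. As vertices we take the ways of prescribing $s$ coordinates. With
rates $n^{s-d}$ this gives a regular sequence with $k=\binom ds$ and $N=n^s$.
Hence with exp(1) costs, the cheapest such set of $\lfloor\al n^s\rfloor$
positions costs $(\ga_k(\al)+o(1))n^{2s-d}$. The axial and planar problems in
three dimensions are the cases $s=1$ and $s=2$, and both have $k=3$.
\end{Example}

\begin{Example}
Put exp(1) costs in the cells of an arbitrary Latin square of order $n$. The
cheapest partial transversal with $\lfloor\al n\rfloor$ cells costs
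$\ga_3(\al)+o(1)$, whatever the square.
\end{Example}

We obtain Theorem \ref{T:main} from a statement about general weights. Let
$\nu$ be a finite measure on a bounded subinterval of $(0,\infty)$. Take a
Poisson process of pairs $(e,w)$ with intensity $r\otimes\nu$, and call such a
pair an \emph{entry} of weight $w$. A \emph{matching} is a set of entries in
disjoint positions, and $M(H,\nu)$ is the largest weight of a matching.

\begin{Thm}\label{T:weights}
There is a number $\phi_k(\nu)$ such that $M(H_N,\nu)/N\to\phi_k(\nu)$ in $L^2$
for every regular sequence of hosts.
\end{Thm}

In particular, if each edge of a hypergraph as above is kept with probability
$c/D$, then the scaled matching number has a limit depending only on $k$ and
$c$.

In Section \ref{S:comparison} we develop two operations on hosts, and in
Section \ref{S:proof} we use them to prove Theorems \ref{T:weights} and
\ref{T:main}. The passage to $\al=1$ needs a separate argument. It is given for
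the axial problem in Section \ref{S:completing}, and for Latin squares in
Section \ref{S:latin}.

\section{Comparison of hosts}\label{S:comparison}
Fix $\nu$ and $\be>0$, and let $\Lambda=\int e^{\be w}\,d\nu(w)$. Let $Z$ be the
sum of $\exp(\be\cdot\text{weight})$ over all matchings, including the empty
one, and let
\[
F(H)=\E\log Z.
\]
Clearly $F$ is additive over disjoint unions of hosts.

The \emph{link} of a vertex $v$ is the measure $\mu_v(a)=r(a\cup\{v\})$ on
tuples $a$ consisting of one vertex from each of the other classes. By a
\emph{cavity function} we mean a function on such tuples of the form
\[
h(a)=\E\prod_{u\in a}\sigma_u,
\]
where $\sigma$ is a random vector of zeros and ones with an arbitrary
distribution. Given the entries of $H-v$, choose a matching with probability
proportional to its term in $Z$. The probability $h(a)$ that it avoids $a$ is a
cavity function. Adding $v$, with entries $(a_i\cup\{v\},w_i)$, multiplies $Z$
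by $1+\sum_i e^{\be w_i}h(a_i)$. We use the identity
$\log(1+y)=\int_0^\infty(1-e^{-sy})e^{-s}\,ds/s$ and average over the Poisson
process of entries at $v$. This gives
\begin{equation}\label{eq:add}
F(H)=F(H-v)+\E\Psi(\mu_v,h),
\end{equation}
where the distribution of $h$ does not depend on $\mu_v$, and
\begin{equation}\label{eq:psi}
\begin{split}
\Psi(\mu,h)&=\int_0^\infty\Bigl(1-\exp\Bigl(-\int g_s(h)\,d\mu\Bigr)\Bigr)
e^{-s}\,\frac{ds}{s},\\
g_s(x)&=\int\bigl(1-\exp(-se^{\be w}x)\bigr)\,d\nu(w).
\end{split}
\end{equation}
Observe that $g_s(0)=0$ and $0\le g_s'\le s\Lambda$, so that
$0\le\Psi(\mu_v,h)\le\Lambda d(v)$.

\begin{Lemma}\label{L:concave}
The function $F$ has the following properties.
\begin{enumerate}
\item It is increasing in the rates. Changing $r$ to $r'$ changes it by at most
$\Lambda\sum_e|r(e)-r'(e)|$.
\item It is a concave function of the link of any one vertex.
\item Suppose that the vertices $v$, independently of each other, choose random
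factors $\theta_v(e)\ge0$ of mean at most $1$ for the positions $e\ni v$. If
$H'$ has rates $r(e)\prod_{v\in e}\theta_v(e)$, then $\E F(H')\le F(H)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first two statements follow from \eqref{eq:add} and \eqref{eq:psi}, since
$1-e^{-x}$ is increasing, concave and 1-Lipschitz for $x\ge0$. For the third we
apply Jensen's inequality to one vertex at a time.
\end{proof}

The exponent in \eqref{eq:psi} is linear in the intensity of the entries at
$v$. Hence (3) also holds if the entries carry labels and the factors depend on
the label.

The second operation is new to our knowledge. To \emph{resample} a class $V_j$
is to replace every $v\in V_j$ by $m_v$ vertices with the same link as $v$,
where the $m_v\ge0$ are independent, identically distributed integers of mean
1. The new vertices get independent entries.

\begin{Thm}\label{T:resample}
Fix $\Delta$, $\eps>0$ and the distribution of the $m_v$. Suppose that $H$ has
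at most $\Delta N$ vertices, and that each vertex of $V_j$ has degree at most
$\Delta$ and codegree at most $\eta$ with every other vertex. Let $H'$ be
obtained by resampling $V_j$. If $\eta$ and $1/N$ are sufficiently small, then
\[
|\E F(H')-F(H)|\le\eps N.
\]
\end{Thm}

The theorem rests on a uniform law of large numbers, whose proof is postponed
to Section \ref{S:uniform}.

\begin{Lemma}\label{L:uniform}
Let $H$ be as in Theorem \ref{T:resample}, and let $\xi_v$, $v\in V_j$, be
independent with a fixed integrable distribution of mean zero. Then, as
$\eta\to0$ and $N\to\infty$,
\[
\E\sup_h\Bigl|\sum_{v\in V_j}\xi_v\Psi(\mu_v,h)\Bigr|=o(N),
\]
where the supremum is over all cavity functions.
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{T:resample}]
We interpolate, in the spirit of \cite{GT} and \cite{BGT}. Let $H_t$ contain
each original vertex of $V_j$ with probability $1-t$, and each new vertex with
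probability $t$, independently. The derivative of $\E F(H_t)$ with respect to
the probability of one vertex is the expected gain from adding it, given that
it is absent. By \eqref{eq:add},
\[
\frac{d}{dt}\E F(H_t)=\E\sum_{v\in V_j}\xi_v\Psi(\mu_v,h_t),\qquad
\xi_v=\frac{m_v'}{1-t}-\frac{\mathbf 1[\text{$v$ is absent}]}{t},
\]
where $m_v'$ is the number of absent new copies of $v$, and $h_t$ is the random
cavity function of $H_t$. The $\xi_v$ are independent and identically
distributed, with $\E\xi_v=0$ and $\E|\xi_v|\le2$. Although $h_t$ depends on
them, Lemma \ref{L:uniform} shows that the derivative is $o(N)$ for each
$t\in(0,1)$. It is bounded by $2\Lambda\Delta^2N$, so the theorem follows by
dominated convergence.
\end{proof}

\subsection{Proof of Lemma \ref{L:uniform}}\label{S:uniform}
The idea, familiar from property testing \cite{GGR}, is that the numbers
$\Psi(\mu_v,h)$ can be estimated from a small sample of the vertices.

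We can write $\xi_v$ as a bounded variable of mean zero plus a variable of
arbitrarily small $L^1$-norm. Since $0\le\Psi\le\Lambda\Delta$, we may therefore
assume, after scaling, that $|\xi_v|\le1$.

Fix an integer $q$ and a small $p>0$. A \emph{sketch} is a set $S$ of at most
$3p\Delta N$ vertices outside $V_j$, together with vectors
$\sigma^1,\dots,\sigma^q\in\{0,1\}^S$. The logarithm of the number of sketches
is $O(p(q+\log(1/p))\Delta N)$. A sketch determines
\[
\hat h(a)=\frac1q\sum_{i=1}^q\prod_{u\in a}\sigma_u^i,\qquad
\psi_v=\min\bigl(\Psi(\mu_v^S,\hat h),\Lambda\Delta\bigr),
\]
where $\mu_v^S$ is $p^{1-k}$ times the restriction of $\mu_v$ to the tuples
contained in $S$.

Given $h$, let $\sigma^1,\dots,\sigma^q$ be independent copies of a random
vector defining $h$, and let $S$ contain each vertex outside $V_j$
independently with probability $p$. Then $\E|h(a)-\hat h(a)|\le q^{-1/2}$ for
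all $a$. Given the $\sigma^i$, the integral $\int g_s(\hat h)\,d\mu_v^S$ has
mean $\int g_s(\hat h)\,d\mu_v$. Its variance is at most
$(s\Lambda)^2p^{-2k}k\Delta\eta$, because disjoint tuples contribute
independently, and the pairs of intersecting tuples have
$\mu_v\otimes\mu_v$-measure at most $k\Delta\eta$. By \eqref{eq:psi},
\[
\E|\Psi(\mu_v,h)-\psi_v|\le\kappa,\qquad\text{where }
\kappa=\Lambda\Delta q^{-1/2}+\Lambda p^{-k}(k\Delta\eta)^{1/2}.
\]
By Markov's inequality, applied to $|S|$ and to the sum of these errors, there
is for every $h$ a sketch with
$\sum_v|\Psi(\mu_v,h)-\psi_v|\le3\kappa\Delta N$. Hoeffding's inequality for
$\sum_v\xi_v\psi_v$ and a union bound over the sketches now give
\[
\frac1N\E\sup_h\Bigl|\sum_v\xi_v\Psi(\mu_v,h)\Bigr|\le
3\kappa\Delta+O\Bigl(\Lambda\Delta^2\sqrt{p(q+\log(1/p))}\Bigr)+o(1).
\]
We let first $\eta\to0$ and $N\to\infty$, then $p\to0$, and finally
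$q\to\infty$.\qed

\section{Proof of the Main Theorem}\label{S:proof}
Let $H_N$ be a regular sequence. In studying $F(H_N)/N$ we may assume that the
classes have size exactly $N$ and that all degrees are exactly 1. Indeed,
divide the rates by the maximum degree, and add isolated vertices until every
class has size $\max_j|V_j|+\lceil\sqrt N\rceil$. The numbers $1-d(v)$ then have
the same sum $T$ in every class, and $\sqrt N\le T=o(N)$. Adding
$T^{1-k}\prod_{v\in e}(1-d(v))$ to $r(e)$ makes all degrees 1 and increases the
codegrees by at most $1/T$. By Lemma \ref{L:concave}, $F$ has changed by
$o(N)$. We let $\eta=o(1)$ be the maximum codegree.

\begin{Lemma}\label{L:upper}
$F(H_N)\le F(K_N)+o(N)$.
\end{Lemma}

\begin{proof}
Resample $V_j$ with Poisson multiplicities. This changes the expected value of
$F$ by $o(N)$. The new class has a Poisson($N$) number of vertices, whose links
are drawn independently and uniformly from the original links. Making this
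number exactly $N$ changes the expected value by at most $\Lambda\sqrt N$. By
concavity it does not decrease when each random link is replaced by its mean.

Hence averaging $r$ over the $j$th coordinate decreases $F$ by at most $o(N)$.
The averaged host has degrees 1 and codegrees at most $\max(\eta,1/N)$, so the
argument can be repeated. After averaging over all coordinates we have $K_N$.
\end{proof}

\begin{Lemma}\label{L:lower}
For every positive integer $b$,
\[
\liminf_{N\to\infty}\frac{F(H_N)}{N}\ge\frac{F(K_b)}{b}-\frac{k\Lambda}{\sqrt b}.
\]
\end{Lemma}

\begin{proof}
Let $B$ be a large multiple of $b$. We transform $H_N$ into a disjoint union of
small complete hosts.

First resample $V_1,\dots,V_{k-1}$ in turn, with multiplicities equal to $B$
with probability $1/B$, and zero otherwise. There are never more than $kBN$
vertices, the degrees stay below $B^k$, and the codegrees below $B^k\eta$. By
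Theorem \ref{T:resample}, the expected value of $F$ changes by $o(N)$. We call
the $B$ copies of a surviving vertex a \emph{block}. For an original position
$e$, let
\[
r^*(e)=r(e)\prod_{u\in e\setminus V_k}m_u.
\]
The link of $v\in V_k$ is now $\sum_{e\ni v}r^*(e)\pi_e$, where $\pi_e$ is the
uniform probability measure on the product of the $k-1$ blocks of $e$.

For $v\in V_k$, the sum $\sum_{e\ni v}r^*(e)$ has mean 1 and variance at most
$kB^{2k}\eta=o(1)$. For a vertex $v\notin V_k$, given that it survives, the sum
has mean $B$ and variance $o(1)$. We decrease the numbers $r^*(e)$ until these
sums are at most 1 and $B$, respectively. The total decrease need not exceed
the sum of the excesses, so afterwards $\E\sum_e r^*(e)=N-o(N)$.

Next, every $v\in V_k$ independently replaces its link by $\pi_e$ with
probability $r^*(e)$, for $e\ni v$, and is deleted with the remaining
probability. By Lemma \ref{L:concave}, the last two changes do not increase the
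expected value of $F$.

The vertices of $V_k$ now have degree 1 and codegrees at most $1/B$. In
particular $F\le\Lambda N$. With probability $1-o(1)$ there are at most $2kN$
vertices in all. We resample $V_k$ with multiplicities equal to $b$ with
probability $1/b$, and zero otherwise. By Theorem \ref{T:resample} with
$\Delta=2k$, this changes the expected value of $F$ by at most
$(\eps_B+o(1))N$, where $\eps_B\to0$ as $B\to\infty$ with $b$ fixed.

We call the $b$ copies of a vertex a \emph{cluster}. Each cluster is attached
to $k-1$ blocks. Given $r^*$, the number of clusters attached to a block is a
sum of independent indicators with mean at most $B/b$, so its expected excess
over $B/b$ is at most $\sqrt{B/b}$. We delete clusters until there is no
excess. The expected number of blocks is less than $kN/B$, so the expected
number of remaining clusters is at least
\begin{equation}\label{eq:clusters}
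\frac Nb\Bigl(1-k\sqrt{b/B}-o(1)\Bigr).
\end{equation}

Finally, every vertex of a block chooses at most one of the clusters attached
to the block, each with probability $b/B$. It gives the factor $B/b$ to the
positions meeting this cluster, and the factor zero to all others. By Lemma
\ref{L:concave}(3), the expected value of $F$ does not increase.

Each cluster, with the vertices that chose it, is now a separate host in which
all rates are $B^{1-k}(B/b)^{k-1}=b^{1-k}$. One class has size $b$, and the
other sizes are binomial with mean $b$. This host contains a copy of $K_b$ from
which, on average, at most $k\sqrt b$ vertices are missing. Its expected
contribution is therefore at least $F(K_b)-k\Lambda\sqrt b$, and it is
nonnegative. We multiply by \eqref{eq:clusters}, and let first $N$ and then $B$
tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:weights}]
Lemma \ref{L:lower} with $H_N=K_N$ shows that $F(K_N)/N$ converges. The two
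lemmas then show that $F(H_N)/N$ has the same limit for every regular sequence.
Since
\[
\be M\le\log Z\le\be M+(\text{number of entries})\cdot\log2,
\]
all limit points of $\E M/N$, for all regular sequences, lie in one interval of
length $O(1/\be)$. As $\be$ is arbitrary, they coincide. Adding an entry of
weight $w$ changes $M$ by at most $w$, so the Poincar\'e inequality for Poisson
processes gives $\operatorname{Var}M\le\sum_e r(e)\int w^2\,d\nu=O(N)$.
\end{proof}

Let $\nu_\lambda$ be Lebesgue measure on $(0,\lambda)$, and write
$\phi(\lambda)=\phi_k(\nu_\lambda)$. We regard the cost of $e$ as the first
point of a Poisson process of rate $r(e)$, and let each point $c<\lambda$ give
an entry of weight $\lambda-c$. Then
\begin{equation}\label{eq:legendre}
M_\lambda:=M(H_N,\nu_\lambda)=\max_s\,(\lambda s-C_s(H_N)).
\end{equation}
In particular $\phi$ is convex. To recover $C_s$ from \eqref{eq:legendre}, we
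have to know that $\phi$ has no corners.

\begin{Lemma}\label{L:smooth}
The function $\phi$ is differentiable on $(0,\infty)$.
\end{Lemma}

\begin{proof}
Let $\nu=(\nu_{\lambda+\eps}+\nu_{\lambda-\eps})/2$. Label each entry of
$K_{2N}$ by $+$ or $-$, according to the term of $\nu$ that it comes from. Let
every vertex choose a sign uniformly, and give the factor 2 to that label and
zero to the other. We obtain two disjoint hosts with rates $N^{1-k}$, weight
measures $\nu_{\lambda\pm\eps}$, and binomial class sizes of mean $N$. We apply
Lemma \ref{L:concave}, divide by $\be N$, and let $N$ and then $\be$ tend to
infinity, to get
\[
\phi(\lambda+\eps)+\phi(\lambda-\eps)\le2\phi_k(\nu).
\]
But $\nu$ is obtained from $\nu_\lambda$ by moving mass $\eps/2$ the distance
$\eps$. Hence $2\phi_k(\nu)\le2\phi(\lambda)+\eps^2$, and the one-sided
derivatives of $\phi$ agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
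We have $0\le\phi(\lambda)\le\min(\lambda,\lambda^2/2)$. Moreover
$\lambda-\phi(\lambda)$ is bounded, since $\E C_N(K_N)=O(N)$ by \cite{FKNP}.
Hence $\phi'$ takes every value in $(0,1)$. Define
\[
\ga_k(\al)=\sup_{\lambda>0}\,(\al\lambda-\phi(\lambda)),\qquad0\le\al\le1.
\]
This function is finite, increasing, convex and lower semicontinuous, and
therefore continuous. The lower bound in the theorem follows from
$C_s\ge\lambda s-M_\lambda$.

For the upper bound, let $\al<\al'<1$ and choose $\lambda$ with
$\phi'(\lambda)=\al'$. If $s$ attains the maximum in \eqref{eq:legendre}, then
\[
M_\lambda-M_{\lambda-\eps}\le\eps s\le M_{\lambda+\eps}-M_\lambda.
\]
Hence $s/N\to\al'$, and $C_s/N\to\al'\lambda-\phi(\lambda)=\ga_k(\al')$, in
probability. Since $C_s$ increases with $s$, it remains to let
$\al'$ tend to $\al$.
\end{proof}

\section{Completing an assignment}\label{S:completing}
Let $\ga_k=\ga_k(1)$. By Example \ref{E:planar}, for every $\eps>0$ we have
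$n^{k-2}A_k(n)\ge\ga_k-\eps$ and $L(n)/n\ge\ga_3-\eps$ with probability
$1-o(1)$. The convergence in Theorem \ref{T:latin} will therefore follow from
\begin{equation}\label{eq:goal}
\limsup n^{k-2}\E A_k(n)\le\ga_k,\qquad\limsup\E L(n)/n\le\ga_3.
\end{equation}
The union bound $\Pr(A_k(n)\le x)\le(n!)^{k-2}x^n$ then gives
$\ga_k\ge e^{k-2}>0$.

A random set $W$ is called \emph{$q$-spread} if $\Pr(S\subseteq W)\le q^{|S|}$
for every set $S$. We use the following theorem, which is Theorem 1.7 of
\cite{FKNP} together with the remark there on exponential costs.

\begin{Thm}\label{T:FKNP}
Let $\mathcal W$ be the set of possible values of a $q$-spread random subset of
a finite set, and suppose they all have size at most $\ell$. If the elements
have independent exp(1) costs, then the expected cost of the cheapest member of
$\mathcal W$ is $O(q\ell)$, with an absolute constant.\qed
\end{Thm}

Completing one given almost complete assignment is too expensive. Instead we
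set aside a random reserve, apply the Main Theorem outside it, and complete at
random. The reserve that is actually used is selected afterwards.

\begin{Lemma}\label{L:select}
Let $X$ and $Y$ be independent arrays of exp(1) costs. Suppose that a
randomized procedure, which sees $X$ but not $Y$, succeeds with probability
$1-o(1)$, and then produces a set $W$ of at most $\ell$ positions. Suppose that
always
\[
\Pr(\text{success and }S\subseteq W\mid X)\le q^{|S|}.
\]
Then on an event of probability $1-o(1)$, depending only on $X$, one can select
a successful run, as a function of $X$ and $Y$, so that the expected $Y$-cost
of $W$ given $X$ is $O(q\ell)$.
\end{Lemma}

\begin{proof}
Take the event that $\Pr(\text{success}\mid X)\ge1/2$. Given such an $X$, and
given success, $W$ is $2q$-spread. Now apply Theorem \ref{T:FKNP}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} for the axial problem]
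Fix small $\theta,\rho>0$, and write the costs as $\min(X/(1-\theta),Y/\theta)$.
Reserve a uniformly random set of $\lfloor\rho n\rfloor$ vertices in each
class. Let $n'=n-\lfloor\rho n\rfloor$ and $u=\lfloor\rho n/(4k)\rfloor$, and
take the $X$-optimal $(n'-u)$-assignment outside the reserve. The run succeeds
if its $X$-cost is at most $(\ga_k+\rho)(n')^{2-k}$. By Theorem \ref{T:main},
this has probability $1-o(1)$.

Join each of the $ku$ remaining vertices outside the reserve to uniformly
random unused reserve vertices from the other classes. Equally many vertices,
at least $\rho n/2$, are left in each class, and we assign them uniformly at
random. The set $W$ of added positions has size at most $2\rho n$.

Given $s$ disjoint positions, there are $(k+1)^s$ ways of specifying in each of
them at most one vertex which is outside the reserve. The other vertices lie in
the reserve with probability at most $\rho^{(k-1)s}$. Given the reserve, the
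positions are all chosen with probability at most $(2e/(\rho n))^{(k-1)s}$.
Hence Lemma \ref{L:select} applies with $q=O_k(n^{1-k})$, uniformly in $\rho$.
Outside the event of that lemma we use the $Y$-optimal assignment, of expected
$Y$-cost $O_k(n^{2-k})$. We get
\[
\limsup n^{k-2}\E A_k(n)\le
\frac{\ga_k+\rho}{(1-\theta)(1-\rho)^{k-2}}+O_k(\rho/\theta).
\]
Let $\rho\to0$ and then $\theta\to0$.
\end{proof}

\section{The cheapest Latin square}\label{S:latin}
We regard a Latin square as a decomposition of the graph $K_{n,n,n}$ into
triangles. The vertices of this graph will be called \emph{points}. They are of
three \emph{kinds}: rows, columns and symbols. A set of edge-disjoint triangles
covers, at each point, equally many edges to the two other kinds. We refer to
this as \emph{balance}.

We will push the uncovered edges into a small corner, as in iterative
absorption \cite{BKLOT,SSS}. The idea of ending with an edge-colouring problem
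is from \cite{KKKMO}. The corner is handled by the following special case of
Theorem 1.1 of Keevash \cite{K}; see also \cite{JP}.

\begin{Thm}\label{T:Keevash}
There is a constant $c>0$ such that every $m'$-regular subgraph of $K_{m,m}$
with $m'\ge(1-c)m$ has a random proper edge-colouring with $m'$ colours which,
as a set of pairs (edge, colour), is $O(1/m)$-spread.\qed
\end{Thm}

We also need two lemmas, which are variants of results in \cite{BD} and
\cite{PSSS}, respectively. They are proved in Section \ref{S:lemmas}.

\begin{Lemma}\label{L:fractional}
Let $\delta$ be small, and let $G\subseteq K_{n,n,n}$. Suppose that the degrees
of each point to the two other kinds are at least $(1-2\delta)n$, and differ by
$o(n)$, uniformly. Then the triangles of $G$ can be given rates
$(1+O(\delta))/n$ whose sum at every edge of $G$ is $1+o(1)$.
\end{Lemma}

\begin{Lemma}\label{L:matching}
Let $0<p\le1$ and let $\ell$ be large. Suppose that a subgraph of
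$K_{\ell,\ell}$ has minimum degree at least $p\ell/2$, and density at least
$p/2$ between any two sets of at least $p\ell/4$ vertices on opposite sides.
Then it has a perfect matching, and a uniformly random one is
$J_p/\ell$-spread, where $J_p=e(64/p^3)^{8/p}$.
\end{Lemma}

\subsection{The reserve}
We fix positive constants
\[
\theta\gg\delta\gg t_4\gg t_3\gg t_2\gg t_1\gg t_0,
\]
each sufficiently small in terms of the previous ones, and let $n\to\infty$.
The constants in $O(\cdot)$ are absolute, and those in $O_\delta(\cdot)$ depend
only on $\delta$. We write the costs as $\min(X/(1-2\theta),Y/\theta,Y'/\theta)$
with three independent exp(1) arrays.

Let $m=\lfloor\delta n\rfloor$ and $m'=m-\lfloor t_4n/\delta\rfloor$. Partition
the symbols into \emph{parts} $P_1,P_4$, the rows into $P_2,P_5$, and the
columns into $P_3,P_6$, where
\[
|P_1|=m',\qquad|P_5|=|P_6|=m.
\]
For $a=1,\dots,5$, \emph{layer} $a$ is the triple $(P_a,P_{a+1},P_{a+2})$, where
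$P_7=P_1$. We give the layers the masses
\[
T_a=t_an^2\quad(a\le3),\qquad T_4=m(m-m')=(t_4+o(1))n^2,\qquad T_5=mm'.
\]
For parts $P_a,P_b$ of different kinds, let $p_{a,b}$ be the total mass of the
layers containing both, divided by $|P_a||P_b|$. Then
\[
p_{1,5}=p_{1,6}=p_{5,6}=1,\qquad p_{2,6}=0,
\]
and the other eight pairs satisfy
\[
t_a/2\le p_{a,b}=O_\delta(t_a)\qquad(1\le a\le4,\ b=a+1,a+2).
\]

The \emph{reserve} $R$ contains each edge between $P_a$ and $P_b$ with
probability $p_{a,b}$, independently of the other edges and of the costs. Let
$G$ be its complement in $K_{n,n,n}$. A layer has one part of each kind. Hence
the expected $R$-degrees of a point to the two other kinds are equal, and they
are less than $3\delta n/2$.

By Hoeffding's inequality, the following hold with probability $1-o(1)$.
\begin{enumerate}
\item[(R1)] For every point, and every pair of points, the number of (common)
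$R$-neighbours in each part is within $n^{2/3}$ of its mean.
\item[(R2)] The number of $R$-edges between any subsets of two parts is within
$n^{5/3}$ of its mean.
\end{enumerate}
If they do not hold, the run fails. A run stops as soon as it fails.

\subsection{The procedure}
\emph{Step 1: A cheap packing.} Consider the host whose vertices are the edges
of $G$, and whose positions of positive rate are the triangles of $G$, with the
rates of Lemma \ref{L:fractional}. Each class has size $n^2-\sum_aT_a+o(n^2)$,
and the codegrees are $O(1/n)$. Theorem \ref{T:main} applies to every sequence
of such graphs $G$, and hence uniformly. Thus with probability $1-o(1)$ there
are edge-disjoint triangles in $G$, of total $X$-cost at most
$(\ga_3+O(\delta))n$, which cover all but $t_0^2n^2$ edges of $G$. We choose
such triangles and call them \emph{old}. If there are none, the run fails.

\smallskip\noindent
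\emph{Step 2: Exceptional points.} Let $Q$ be the set of points on more than
$t_0n$ uncovered edges of $G$. Then $|Q|\le2t_0n$. Discard the old triangles
meeting $Q$. For each $x\in Q$ in turn, take sets $U,U'$ of $G$-neighbours of
$x$ outside $Q$, of the two kinds, of equal size and as large as possible. They
omit $O(t_0n)$ of the $G$-neighbours of $x$.

The edges of $G$ between $U$ and $U'$ which are not yet in a new triangle form
a graph in which every vertex misses $O(\delta n)$ edges. Lemma
\ref{L:matching} applies with $p=1$. We choose a uniformly random perfect
matching, and form \emph{new} triangles by joining its edges to $x$. When all
of $Q$ has been treated, we discard the old triangles which share an edge with
a new one.

A point $y\notin Q$ loses $O(|Q|)$ old triangles because of edges at $y$. Its
other losses are caused by new triangles containing the edge opposite to $y$ in
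an old triangle. There are at most $n|Q|$ candidates for these, and the set of
new triangles is $O(1/n)$-spread. The probability that at least $s$ candidates
are chosen is therefore at most
\[
\binom{n|Q|}{s}\,O(1/n)^s\le O(t_0n/s)^s,
\]
which is at most $2^{-s}$ if $s$ is a large constant times $t_0n$. Hence with
probability $1-o(1)$, every point is now on $O(t_0n)$ uncovered edges of $G$.
Otherwise the run fails.

\smallskip\noindent
\emph{Step 3: The remaining edges of $G$.} We treat the uncovered edges $xy$ of
$G$ in turn. Say $x\in P_a$ and $y\in P_b$. Either $P_a$ and $P_b$ lie in one
of the layers $1,\dots,4$, and we let $P_c$ be the third part of the first such
layer, or $\{a,b\}=\{2,6\}$, and we let $c=4$. We add the triangle $xyz$, where
$z$ is uniform among the points of $P_c$ for which $xz$ and $yz$ are uncovered
edges of $R$, and which have been chosen fewer than $\sqrt{t_0}\,n$ times.

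Throughout this step, every point is on $O(\sqrt{t_0}\,n)$ covered edges of
$R$, and $O(\sqrt{t_0}\,n)$ points have been chosen too often. By (R1), the
number of choices for $z$ is always at least
\begin{equation}\label{eq:choices}
p_{a,c}\,p_{b,c}\,\delta n/4.
\end{equation}
No edge between $P_1$ and $P_5\cup P_6$ is used.

\smallskip\noindent
\emph{Step 4: Emptying the reserve.} There are four stages $a=1,2,3,4$. In
stage $a$ we treat the points $x\in P_a$ in turn. Let $N_x$ and $N_x'$ be the
sets of $R$-neighbours of $x$ in $P_{a+1}$ and $P_{a+2}$, and let
$U\subseteq N_x$ and $U'\subseteq N_x'$ consist of those joined to $x$ by
uncovered edges. Because of the earlier stages, and since $p_{2,6}=0$, there
are no other uncovered edges at $x$, except that for $a=1$ there are $m$ edges
to each of $P_5$ and $P_6$. By balance, $|U|=|U'|$. We choose a uniformly
random perfect matching among the uncovered edges between $U$ and $U'$, and
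join its edges to $x$.

We check that Lemma \ref{L:matching} applies. Write $t=t_a$ and
$p=p_{a+1,a+2}$, and observe that $t$ is small in terms of $\delta$ and of a
lower bound for $p$. An earlier stage $c$ covers $O_\delta(t_cn)$ edges at each
point. Hence when stage $a$ begins, each point is on at most $t^2n$ covered
edges of $R$. No further edge at $x$ is covered before $x$ is treated. So $U$
and $U'$ omit at most $t^2n$ points of $N_x$ and $N_x'$, and their size $\ell$
is at least $tn/2$.

The run fails if, when $x$ is reached, some $y\in N_x$ has more than $t^{3/2}n$
edges to $N_x'$ which were covered in stage $a$, or if the same holds with
$N_x$ and $N_x'$ interchanged. If it does not fail, then each point of
$U\cup U'$ is on at most $2t^{3/2}n\le4\sqrt t\,\ell$ covered $R$-edges between
$U$ and $U'$. The degree condition of Lemma \ref{L:matching} now follows from
(R1), and the density condition from (R2). Thus the matching exists, and is
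$2J_p/(tn)$-spread given the past.

To bound the probability of failure, fix $x$ and $y\in N_x$. There are
$O_\delta(tn)$ earlier points $x'\in P_a$ with $y\in N_{x'}$. For each of them,
the conditional probability that $y$ is matched into $N_x'$ is at most
\[
\frac{2J_p}{tn}\,|N_x'\cap N_{x'}'|=O_\delta(J_p\,t),
\]
by (R1). These bounds sum to $O_\delta(J_p\,t^2n)\le t^{3/2}n/2$. The case
$y\in N_x'$ is the same. By Azuma's inequality and a union bound, failure has
probability $o(1)$.

\smallskip
After a successful run, the uncovered edges are all the edges between $P_1$ and
$P_5\cup P_6$, together with a graph $\Gamma$ between $P_5$ and $P_6$. By
balance, $\Gamma$ is $m'$-regular. Every proper edge-colouring of $\Gamma$ with
the symbols of $P_1$ completes a Latin square.

\subsection{The cost}
Let $W$ be the set of triangles added in Steps 2--4. Steps 2 and 3 add
$O(t_0n^2)$ triangles. Each triangle of stage $a$ uses one of the $T_a+o(n^2)$
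reserve edges between $P_a$ and $P_{a+2}$. Hence $|W|\le2t_4n^2$.

We claim that
\begin{equation}\label{eq:spread}
\Pr(\text{success and }S\subseteq W\mid X)\le O\bigl(1/(\delta n)\bigr)^{|S|}.
\end{equation}
We may assume that the triangles of $S$ are edge-disjoint. Specify for each of
them the step in which it is added and, for Step 3, which of its edges is in
$G$. There are at most $5^{|S|}$ possibilities. A triangle of Step 3 requires
its two other edges to be in $R$. A triangle of Step 4 determines its stage
$a$, and requires its two edges at $P_a$ to be in $R$. These requirements
concern distinct edges, and so are independent. Given $R$, we bound the
probability that the triangles are chosen by conditioning successively on the
past. Each triangle then contributes one of the factors
\begin{align*}
&O(1/n)&&\text{in Step 2,}\\
&p_{a,c}\,p_{b,c}\cdot\frac{4}{p_{a,c}\,p_{b,c}\,\delta n}=\frac4{\delta n}
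&&\text{in Step 3, by \eqref{eq:choices},}\\
&p_{a,a+1}\,p_{a,a+2}\cdot\frac{2J_p}{t_an}=O_\delta(J_p\,t_a/n)\le\frac1n
&&\text{in Step 4.}
\end{align*}
This proves \eqref{eq:spread}.

By Lemma \ref{L:select}, on an event of probability $1-o(1)$ depending only on
$X$, we can select a successful run in which $W$ has expected $Y$-cost
$O(t_4n/\delta)$. Its graph $\Gamma$ is independent of $Y'$. By Theorems
\ref{T:Keevash} and \ref{T:FKNP}, it has a colouring of expected $Y'$-cost
$O(m)=O(\delta n)$. Outside this event we use the $Y$-optimal Latin square,
which by the same two theorems has expected $Y$-cost $O(n)$. Altogether,
\[
\limsup\frac{\E L(n)}{n}\le\frac{\ga_3+O(\delta)}{1-2\theta}
+O\Bigl(\frac{t_4}{\delta\theta}\Bigr)+O\Bigl(\frac{\delta}{\theta}\Bigr).
\]
The right hand side can be made arbitrarily close to $\ga_3$. This establishes
\eqref{eq:goal}, and with it Theorem \ref{T:latin}.

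\subsection{Proofs of Lemmas \ref{L:fractional} and \ref{L:matching}}
\label{S:lemmas}

\begin{proof}[Proof of Lemma \ref{L:fractional}]
Let the degrees differ by at most $\zeta n$, where $0<\zeta=o(1)$. For a
function $f$ on the edges of $K_{n,n,n}$, let $f(x)$ be half its sum at the
point $x$, and $\bar f$ one third of its total sum. Define a function on
triangles by
\[
Sf(xyz)=\frac{f(xy)+f(yz)+f(xz)}{n}-\frac{f(x)+f(y)+f(z)}{n^2}
+\frac{\bar f}{n^3}.
\]
In the maximum norm, $\|Sf\|\le7\|f\|/n$. Suppose that at each point the sums
of $f$ towards the two other kinds differ by at most $\zeta n$. Then
$\sum_zf(xz)$ is within $\zeta n/2$ of $f(x)$, similarly for $y$, and
$\sum_zf(z)$ is within $\zeta n^2$ of $\bar f$. Hence
\[
\Bigl|\sum_zSf(xyz)-f(xy)\Bigr|\le2\zeta.
\]

Let $r_0=1/n$ on the triangles of $G$. Given $r_j$, let $f_j$ be zero outside
$G$, and on an edge of $G$ let it be 1 minus the sum of $r_j$ at that edge. Put
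$r_{j+1}=r_j+Sf_j$ on the triangles of $G$. By balance, $f_j$ satisfies the
supposition above. An edge of $G$ lies in at most $4\delta n$ triangles that
are not in $G$, so
\[
\|f_0\|\le4\delta,\qquad\|f_{j+1}\|\le28\delta\|f_j\|+2\zeta.
\]
For $j=\lceil\zeta^{-1/2}\rceil$ we get $\|f_j\|=o(1)$ and
$\|r_j-r_0\|=O(\delta/n)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:matching}]
Hall's condition follows from the degree assumption for sets of size at most
$p\ell/2$ or more than $\ell-p\ell/2$, and from the density assumption for the
other sets.

Let $S$ be a set of at most $p\ell/8$ edges, let $uu'\notin S$, and let $M$ be
a perfect matching containing $S$ and $uu'$. Write $M(x)$ for the partner of
$x$. Let $I$ and $I'$ be the sets of partners of the neighbours of $u$ and of
$u'$, omitting the vertices of $S$ and $uu'$. Both have size at least
$p\ell/4$, so at least $p^3\ell^2/64$ edges $xx'\notin M$ join $x\in I$ to
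$x'\in I'$. For each of them we can replace $uu'$, $xM(x)$, $M(x')x'$ by
$uM(x)$, $xx'$, $M(x')u'$. The result is a perfect matching containing $S$, and
it arises in at most $\ell$ ways. Hence for a uniformly random $M$,
\[
\Pr(uu'\in M\mid S\subseteq M)\le J/\ell,\qquad\text{where }J=64/p^3.
\]
This gives the required bound for sets of at most $p\ell/8$ edges.

The probabilities $\Pr(uu'\in M)$ form a doubly stochastic matrix with entries
at most $J/\ell$. By the Egorychev--Falikman theorem its permanent is at least
$\ell!/\ell^\ell$, so there are at least $\ell!/J^\ell$ perfect matchings. A
set of $s>p\ell/8$ edges is therefore contained in $M$ with probability at most
$J^\ell(\ell-s)!/\ell!\le(eJ^{8/p}/\ell)^s$.
\end{proof}

\section{Remarks}
We have not evaluated $\ga_k$ for $k\ge3$. By Theorem \ref{T:latin}, the
prediction of \cite{MMR} for the axial problem in three dimensions is
equivalent to the same prediction for Latin squares, and every asymptotic bound
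for one of the problems holds for the other.

Theorem \ref{T:main} cannot be extended to $\al=1$ for all hosts, since the
addition table of a cyclic group of even order has no transversal. We expect
the extension to hold for all the problems in Example \ref{E:planar}. For
$d\ge4$ and $s\ge2$, what is missing is a replacement for Section
\ref{S:latin}.

Finally, our hosts are $k$-partite, and the proof of Lemma \ref{L:lower}
produces $k$-partite pieces. To treat general hypergraphs in this way, and in
particular Steiner triple systems, one would have to show that the complete
$k$-uniform hypergraph has the same limit as the complete $k$-partite one. We
have not proved this.

\end{document}
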